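\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vp}{\varphi}
\newcommand{\st}{\mathfrak s}
\newcommand{\lto}{\rightsquigarrow}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

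\begin{document}

\title{\bf Generic absence of collisions and global well-posedness for rigid bodies in an incompressible inviscid fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rigid bodies in a perfect incompressible fluid can hit each other, or the container, in finite time. We prove that in three dimensions collisions are unstable in the energy norm, for any number of smooth bodies of any shape. A change of the external force of size $\eps$ in $L^1_tL^2_x$ produces a smooth solution, on any prescribed time interval, in which all gaps stay larger than a constant multiple of $\eps$. The repulsion comes from small-scale oscillations of the fluid, which draw their energy from the approaching bodies. Consequently, the data that lead to a collision before a given time are nowhere dense. For a residual set of finite-energy initial velocities and forces, the measure-valued solution is unique, global, free of collisions and atomic, and it satisfies the energy equality. It is also the strong vanishing viscosity limit, under slip as well as no-slip conditions.
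\end{abstract}

{\bf Key words.} Euler equations, fluid--rigid body interaction, collisions, measure-valued solutions, generic well-posedness, inviscid limit.
\bigskip

{\bf AMS subject classifications.} 35Q31, 35Q35, 35R37, 74F10, 76B03.

\section{Introduction}

A bounded smooth domain $\Omega\subset\R^3$ is filled with an incompressible inviscid fluid of density one and with $N$ rigid bodies. Initially the bodies occupy smooth domains $\B_1,\dots,\B_N$ whose closures are disjoint subsets of $\Omega$. Their densities are smooth and bounded away from zero, and the initial fluid domain $\F_0$ is connected. A position of the bodies is an element $q=(q_1,\dots,q_N)$ of $SE(3)^N$. We write
\[
\B_i(q)=q_i(\B_i),\qquad \B_0(q)=\R^3\setminus\overline\Omega,\qquad \F_q=\Omega\setminus\bigcup_{i=1}^N\overline{\B_i(q)},
\]
and $\vr_q$ for the density of the whole system. The smallest gap is
\[
h(q)=\min_{0\le i<j\le N}\dist(\B_i(q),\B_j(q)),\qquad h_0=h(\mathrm{id}).
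\]
Let $Q$ be the connected component of $\{h>0\}$ containing the identity. A \emph{collision} occurs when $h$ tends to zero.

Let $\mc R$ be the space of rigid velocity fields. The $i$-th body has mass $m_i$, center of mass $x_i$, inertia tensor $\mathbb J_i$ and velocity $\xi_i=\ell_i+\omega_i\times(x-x_i)\in\mc R$. Thus $\partial_tq_i=\xi_i\circ q_i$, which we abbreviate to $\dot q=\xi q$. We put $\xi_0=0$. Under an external force $f$ per unit mass, the fluid obeys
\begin{equation}\label{fluid}
\left\{
\begin{array}{ll}
\partial_tu+u\cdot\nabla u+\nabla p=f,\quad \dv u=0&\text{in }\F_{q(t)},\\
u\cdot n=\xi_i\cdot n&\text{on }\partial\B_i(q(t)),\quad 0\le i\le N,
\end{array}\right.
\end{equation}
where $n$ points out of the fluid. The bodies obey
\begin{equation}\label{body}
\left\{
\begin{array}{l}
\displaystyle m_i\ell_i'=\int_{\partial\B_i(q)}p\,n+\int_{\B_i(q)}\vr_qf,\\[3mm]
\displaystyle (\mathbb J_i\omega_i)'=\int_{\partial\B_i(q)}(x-x_i)\times p\,n+\int_{\B_i(q)}\vr_q\,(x-x_i)\times f .
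\end{array}\right.
\end{equation}
We extend $u$ by $\xi_i$ inside the bodies. The energy space and its scalar product are
\[
H_q=\{u\in L^2_\sigma(\Omega):\ u|_{\B_i(q)}\in\mc R,\ 1\le i\le N\},\qquad \langle u,v\rangle=\int_\Omega\vr_q\,u\cdot v .
\]
Here $L^2_\sigma$ consists of the divergence-free fields with zero normal trace. The corresponding norm is $\|\cdot\|$, and $\xi[u]\in\mc R^N$ denotes the rigid parts of $u$. Let $V_q$ be the dense subspace of $H_q$ consisting of fields whose fluid part is smooth on $\overline{\F_q}$. We write $H_0$, $V_0$ for these spaces at $q=\mathrm{id}$. The initial conditions are $q(0)=\mathrm{id}$ and $u(0)=u_0\in H_0$.

\subsection{Discussion and main results}

Our first theorem says that an arbitrarily small force prevents all collisions.

\begin{Theorem}\label{thm:main}
There is $c>0$, depending only on the upper and lower bounds of the densities, with the following property. Let $u_0\in V_0$, $T>0$, $f\in L^1(0,T;L^2(\Omega))$ and $\eps>0$. Then there is $g\in C^\infty([0,T]\times\overline\Omega)$ with
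\[
\|g-f\|_{L^1(0,T;L^2(\Omega))}\le\eps
\]
such that \eqref{fluid}--\eqref{body}, with force $g$ and initial velocity $u_0$, has a smooth solution on $[0,T]$, and
\begin{equation}\label{gap}
h(q(t))\ \ge\ \frac{c\,h_0\,\eps}{\|u_0\|+\|f\|_{L^1(0,T;L^2(\Omega))}+\eps}\qquad\text{for all }t\in[0,T].
\end{equation}
\end{Theorem}

The constant does not depend on $T$, on $N$ or on the shapes. Flat contacts, simultaneous contacts and jamming are all covered. The total impulse and the total work of $g-f$ are $O(\eps)$, so the added force is far too weak to stop a body. The bodies are stopped by the pressure of the fluid.

Our second theorem concerns the Fr\'echet space of finite-energy data
\[
\mc X=H_0\times L^1_{loc}([0,\infty);L^2(\Omega)).
\]
Measure-valued solutions, their compatibility function $k$, and Leray--Hopf solutions of the viscous system are defined in Section \ref{s:def}. All solutions are considered up to their first collision.

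\begin{Theorem}\label{thm:generic}
For all $T,K>0$ there is an open dense set of data in $\mc X$ for which no measure-valued solution with $\int k\,dt\le K$ has a collision at a time $t\le T$. Moreover, there is a dense $G_\delta$ set $\mc G\subset\mc X$ such that the following holds for every $(u_0,f)\in\mc G$.
\begin{itemize}
\item[(i)] The system \eqref{fluid}--\eqref{body} has a weak solution with $q\in C^1([0,\infty);Q)$ and $u\in C([0,\infty);L^2(\Omega))$. In particular, the bodies never collide. This solution satisfies the energy equality.
\item[(ii)] Every measure-valued solution with these data has the positions $q(t)$, the Young measure $\delta_{u(t,x)}$, and no dissipation defect.
\item[(iii)] Let $(q^\nu,u^\nu)$ be Leray--Hopf solutions with these data and viscosity $\nu$, under no-slip or Navier slip conditions, continued up to their first collision. For each $T$ they have no collision on $[0,T]$ if $\nu$ is small. As $\nu\to0$, $q^\nu\to q$ uniformly on $[0,T]$ and $u^\nu\to u$ in $L^\infty(0,T;L^2(\Omega))$.
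\end{itemize}
\end{Theorem}

\begin{Remark}
Some data must be excluded. Let a homogeneous ball move along a diameter of a spherical container, in potential flow and with $f=0$. In a gap of thickness $h+r^2$, a squeezing flow of size $r/(h+r^2)$ has energy bounded independently of $h$. By Kelvin's minimum principle the added mass stays bounded, so the ball reaches the wall with nonzero speed.

The force is part of the generic data. We do not prove the analogous statement for $f=0$ and generic $u_0$. The third dimension is used in Section \ref{s:shear}, and we make no claim in the plane.
\end{Remark}

Smooth solutions of \eqref{fluid}--\eqref{body} exist locally in time \cite{HST,GST}. Caggio, Kreml, Ne\v casov\'a, Roy and Tang \cite{CKNRT} introduced measure-valued solutions of this system, in the spirit of DiPerna and Majda \cite{DM}, and extended to them the weak-strong uniqueness principle of \cite{BDS}. Their construction starts from the viscous solutions of \cite{GH}, which exist up to the first collision. Li and Wiedemann \cite{LW} treated the compressible case, again before contact, and drew attention to the dependence of the test functions on the approximation. Theorem \ref{thm:generic} shows that, for generic data, the theory of \cite{CKNRT} is global and gives uniqueness without any assumption that a strong solution exists.

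Viscosity with no-slip conditions prevents collisions in several geometries \cite{H,HT}. In a perfect fluid, finite-time collisions were established in the plane by Houot and Munnier \cite{HM}, Munnier and Ramdani \cite{MR} and Coutand \cite{C}; see also the survey \cite{O}. Feireisl and M\'acha \cite{FM} prescribed the motion of bodies in a compressible perfect fluid by convex integration, which gives non-smooth and non-unique solutions. The smoothness in Theorem \ref{thm:main} is what allows us to draw conclusions about \emph{all} solutions with nearby data. We know of no earlier result on the generic absence of collisions in an inviscid fluid.

The passage from a dense set of smooth solutions to generic well-posedness goes back to Lions \cite{L} for a planar fluid without bodies; see Galeati \cite{Ga}. In three dimensions such conclusions were conditional on the existence of smooth solutions \cite{LMP,Li}, and smooth solutions can blow up, see \cite{ABC} and the references there. Our proof therefore has to deal with singularities of the fluid as well as with collisions. For the no-slip inviscid limit, the known general results are criteria of Kato's type \cite{K,Su}.

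The mechanism behind \eqref{gap} is Fermi acceleration. Thin jets running back and forth across a gap of width $h$ gain energy like $h^{-2}$ as the gap closes. Jets of initial energy $\eps^2$ therefore act as a repulsive potential $\eps^2h_0^2/h^2$. To use this, we must move, turn and reshape the jets at negligible cost. The closest earlier work is that of Shnirelman \cite{Sh}, who connected planar parallel flows with equal energy and momentum by forces small in $L^1_tL^2_x$. We owe to him the idea of exchanging layers and making them collide. We also use subsolutions as in \cite{DS,SW}, large-amplitude oscillations as in \cite{Ch}, and Kac's route from binary collisions to the Gaussian law \cite{Kac}.

Section \ref{s:def} contains the definitions and some kinematics. In Section \ref{s:sub} we construct collision-free subsolutions, in which the repulsive potential appears as a Reynolds stress. In Section \ref{s:shear} we connect shear flows of equal energy. Section \ref{s:smooth} replaces the Reynolds stress by oscillations and proves Theorem \ref{thm:main}. Section \ref{s:wsu} proves Theorem \ref{thm:generic} by a relative energy estimate. Three elementary constructions are given in Section \ref{s:app}.

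\section{Measure-valued solutions and smooth motions}\label{s:def}

Derivatives of a field in $V_q$ are always taken separately in the fluid and in each body. The symmetric gradient is $\DD$. A \emph{test function} along a Lipschitz curve $q:[0,\tau]\to Q$ is a family $\vp(t)\in V_{q(t)}$ whose rigid parts are Lipschitz in time and whose fluid part is the restriction of a field in $W^{1,\infty}(0,\tau;C^2(\overline\Omega))$. The following is the definition of \cite{CKNRT}, adapted to several bodies, to a force, and to these test functions.

\begin{Definition}\label{def:mv}
A triplet $(q,Y,\D)$ is a measure-valued solution on $[0,S)$ with data $(u_0,f)$ if:
\begin{enumerate}
\item $q:[0,S)\to Q$ is locally Lipschitz, $q(0)=\mathrm{id}$, and $0\le\D\in L^\infty_{loc}([0,S))$.
\item $Y_{t,x}$ is a Young measure on $\R^3$ which is a Dirac mass inside the bodies. Its barycenter satisfies $u(t)\in H_{q(t)}$ and $\dot q=\xi[u]q$.
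\item There are matrix-valued measures $\mu(t)$ on $\overline{\F_{q(t)}}$ such that, for a.a.\ $\tau$ and all test functions,
\begin{equation}\label{mom}
\langle u,\vp\rangle(\tau)-\langle u_0,\vp(0)\rangle=\int_0^\tau\Big(\langle u,\partial_t\vp\rangle+\int_{\F_q}\langle Y;U\otimes U\rangle:\nabla\vp+\int\nabla\vp:d\mu+\langle f,\vp\rangle\Big).
\end{equation}
\item For a.a.\ $\tau$,
\begin{equation}\label{en}
\frac12\int_\Omega\vr_q\langle Y_{\tau,x};|U|^2\rangle+\D(\tau)\le\frac12\|u_0\|^2+\int_0^\tau\langle f,u\rangle .
\end{equation}
\item $|\int\nabla\vp:d\mu(t)|\le k(t)\D(t)\|\vp\|_{C^1(\overline{\F_q})}$ for some $0\le k\in L^1_{loc}([0,S))$.
\end{enumerate}
It is a weak solution if $Y=\delta_u$ and $\D=0$.
\end{Definition}

For a \emph{Leray--Hopf solution} with viscosity $\nu$ we require $Y=\delta_u$ and $\D=0$. We add $-2\nu\int_0^\tau\int_{\F_q}\DD u:\DD\vp$ to the right of \eqref{mom} and $2\nu\int_0^\tau\int_{\F_q}|\DD u|^2$ to the left of \eqref{en}. We ask for \eqref{mom} only when $\vp(t)\in C^\infty_c(\Omega)$. This covers the no-slip condition \cite{DE} and Navier's condition with any nonnegative friction \cite{GH}.

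\medskip
We next fix a lifting of rigid velocities, as in \cite{IW,CKNRT}. For $\eta\in\mc R$ let $A_\eta$ be a vector potential depending linearly on $\eta$. Let $\chi_i(q,x)$ be smooth cutoffs, equal to one near $\overline{\B_i(q)}$, with disjoint compact supports in $\Omega$, locally uniformly in $q\in Q$. Put
\[
\Lambda(q,\xi)=\sum_{i=1}^N\curl\big(\chi_i(q,\cdot)A_{\xi_i}\big).
\]
A smooth volume-preserving diffeomorphism $\Psi$ of $\Omega$ is \emph{admissible from $q$ to $q'$} if it is the identity near $\partial\Omega$ and equals $q_i'q_i^{-1}$ near $\overline{\B_i(q)}$. For small $z\in\mc R^N$, the time-one map $\Psi_{q,z}$ of $\Lambda(q,z)$ is admissible from $q$ to $e^zq$. The push-forward $\Psi_*\vp=(\nabla\Psi\,\vp)\circ\Psi^{-1}$ maps $H_q$ onto $H_{q'}$. Let $\PP=\PP_q$ be the orthogonal projection of $L^2(\Omega;\vr_q\,dx)$ onto $H_q$. Testing $w$ with $\Psi_*\vp$ gives
\begin{equation}\label{proj}
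\|\PP_{q'}w\|\le\|\PP_q(w\circ\Psi)\|+C\|\nabla\Psi-I\|_{L^\infty}\|w\|\qquad\text{if }\|\nabla\Psi-I\|_{L^\infty}\le\tfrac12 .
\end{equation}
The projection is computed from Neumann problems and a finite linear system. It therefore maps piecewise smooth fields into $V_q$ and preserves smooth dependence on parameters.

A \emph{motion} on $[0,T]$ is a pair $(q,v)$ with $q:[0,T]\to Q$, $q(0)=\mathrm{id}$, $v(t)\in V_{q(t)}$ and $\dot q=\xi[v]q$, such that $q$ is smooth and $v$ is smooth on the closure of the space-time fluid domain. Its \emph{acceleration} is
\[
\A[v]=\PP(\partial_tv+v\cdot\nabla v).
\]
We have $\frac{d}{dt}\frac12\|v\|^2=\langle\A[v],v\rangle$. By the Helmholtz decomposition, a motion solves \eqref{fluid}--\eqref{body} if and only if $\A[v]=\PP f$.

\begin{Lemma}\label{l:kin}
Let $(q,v)$ be a motion and let $z_j(t)\in V_{q(t)}$, $1\le j\le J$, be smooth in $t$. For each smooth $\beta:[0,T]\to\R^J$ with $\sup|\beta|$ small and $\sum\beta_j(0)z_j(0)=0$, there are a motion $(q^\beta,v^\beta)$ and admissible maps $\Psi_t$ from $q(t)$ to $q^\beta(t)$ such that $\|\Psi_t-\mathrm{id}\|_{C^2}\le C|\beta|$ and
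\begin{gather*}
v^\beta\circ\Psi_t=v+\sum\beta_j'z_j+O\big(|\beta|(1+|\beta'|)\big)\quad\text{piecewise in }C^1,\\
\|\A[v^\beta]-\PP F\|\le\Big\|\A[v]+\sum\beta_j''z_j-\PP F\Big\|+C\big(|\beta|+|\beta'|+|\beta'|^2+|\beta||\beta''|\big).
\end{gather*}
Here $F$ ranges over any bounded subset of $C^1(\overline\Omega)$, and $C$ does not depend on $\beta$.
\end{Lemma}

\begin{proof}
For $\beta\in\R^J$ let $z=\sum\beta_jz_j(t)$ and $\Psi=\Psi_{q(t),\xi[z]}$. The field $z-\Lambda(q,\xi[z])$ vanishes in the bodies, and in the fluid it is divergence-free and tangent to the boundary. Let $E$ be its time-one map, and let $X_t$ be the flow of $v$. Then $y(t,\beta,\cdot)=\Psi\circ E\circ X_t$ is smooth in all variables, on $\overline{\F_0}$ and on each body. At $\beta=0$ we have $y=X_t$ and $\partial_{\beta_j}y=z_j\circ X_t$. The maps $y(t,\beta(t),\cdot)$ form the flow of a motion. The claims follow by differentiating them once and twice in time and using \eqref{proj}.
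\end{proof}

\section{Existence of collision-free subsolutions}\label{s:sub}

An \emph{elementary stress} in $\F_q$ is a tensor field $a(x)^2e\otimes e$, where $e$ is a constant unit vector, $a\in C_c^\infty(\F_q)$ and $\int a^2=2$. It represents oscillations of energy one.

\begin{Proposition}\label{p:sub}
Let $u_0\in V_0$, $f\in C_c^\infty((0,T)\times\Omega)$ and $\eps,\delta>0$. Put
\[
M=\|u_0\|+(\sup\vr)^{1/2}\|f\|_{L^1L^2},\qquad h_*=\frac{\eps h_0}{M+2\eps}.
\]
There is a motion $(q,v)$ on $[0,T]$ with $\|v(0)-u_0\|\le\delta$, $\|v\|\le M+3\eps$, $h(q)\ge\frac34h_*$ and
\begin{equation}\label{m}
m(t):=\eps^2+\frac12\|u_0\|^2+\int_0^t\langle f,v\rangle-\frac12\|v(t)\|^2\ \ge\ \frac{\eps^2}4 .
\end{equation}
Moreover, $[0,T]$ splits into finitely many closed intervals, on each of which
\begin{equation}\label{sub}
\|\A[v]+\PP\dv R-\PP f\|\le\delta,\qquad R(t,x)=m(t)\sum_i\gamma_iR_i(x).
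\end{equation}
Here $\sum\gamma_iR_i$ is a finite convex combination of elementary stresses, which are supported in $\F_{q(t)}$ for all $t$ in the interval.
\end{Proposition}

The quantity $m=\frac12\int\tr R$ is the energy stored in oscillations. By \eqref{m}, it consists of $\eps^2$ and of what the motion has lost.

\subsection{The repulsive potential}

Let $\mc K=\{q\in Q:h(q)\ge h_*/2\}$, which is compact. For $\vp\in H_q$ with $\DD\vp\in L^\infty(\F_q)$, let $\st(\vp)$ be the essential supremum over $\F_q$ of the largest eigenvalue of $\DD\vp$. Since $\tr\DD\vp=0$, we have $|\DD\vp|\le C\st(\vp)$. By Korn's inequality,
\begin{equation}\label{korn}
\|\vp\|_{1,6}:=\|\vp\|_{W^{1,6}(\F_q)}+|\xi[\vp]|\le C_{\mc K}\big(\st(\vp)+\|\vp\|\big),\qquad q\in\mc K .
\end{equation}
Define
\[
W(q)=\frac{\eps^2h_0^2}{2h(q)^2},\qquad dW(q)[\xi]=\frac d{ds}\Big|_{s=0}W(e^{s\xi}q).
\]
The next lemma says that a stress of energy $W$ can exert the force $-dW$. The exponent $2$ is the largest one for which its proof works.

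\begin{Lemma}\label{l:barrier}
For every $\eta>0$ there is a positive function $\widetilde W$, smooth near $\mc K$, such that $|\widetilde W-W|\le\eta$ on $\mc K$ and
\[
-d\widetilde W(q)\big[\xi[\vp]\big]\le2\widetilde W(q)\,\st(\vp)+\eta\|\vp\|_{1,6}
\]
for all $q\in\mc K$ and all $\vp$ as above.
\end{Lemma}

\begin{proof}
Let $\xi=\xi[\vp]$, and let $q'$ be a point within a small distance $\kappa$ of $q$ at which the Lipschitz function $h$ is differentiable. Take $x\in\partial\B_i(q')$ and $y\in\partial\B_j(q')$, $i\ne j$, with $|x-y|=h(q')$. The vector $e=(x-y)/h(q')$ is normal to both boundaries. Since $h(e^{s\xi}q')\le|e^{s\xi_i}x-e^{s\xi_j}y|$, with equality at $s=0$, we have
\[
dh(q')[\xi]=(\xi_i(x)-\xi_j(y))\cdot e .
\]
By minimality, a point of $[x,y]$ at distance $s$ from the nearer end is at distance at least $s$ from every $\B_l(q')$, $0\le l\le N$. After removing pieces of length $C\kappa$ at both ends, we thus obtain a segment $[\tilde x,\tilde y]\subset\F_q$. Mollifying $\vp$ and integrating along this segment gives
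\[
(\vp(\tilde x)-\vp(\tilde y))\cdot e\le h(q')\,\st(\vp).
\]
Within distance $C\kappa$ of $\tilde x$ there is a point of $\partial\B_i(q)$ whose normal is within $C\kappa$ of $\pm e$. There the normal components of $\vp$ and $\xi_i$ agree. The same holds at $\tilde y$. Since $W^{1,6}\subset C^{1/2}$, we get $dh(q')[\xi]\le h(q')\st(\vp)+C\kappa^{1/2}\|\vp\|_{1,6}$, and hence
\[
-dW(q')[\xi]\le2W(q')\st(\vp)+C\kappa^{1/2}\|\vp\|_{1,6}.
\]
Let $\widetilde W(q)$ be the average of $W(qg)$ against a smooth probability density on $SE(3)^N$ concentrated near $g=\mathrm{id}$. Averaging the last inequality proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{p:sub}}

We fix $\eta$ small in terms of $\eps$, $\delta$, $M$ and $C_{\mc K}$, and take $\widetilde W$ from Lemma \ref{l:barrier}.

\medskip\noindent
\emph{Step 1: coordinates.} Let $\mc H=\mc R^N\times L^2_\sigma(\F_0)$ and $\mc V=\mc R^N\times(H^1\cap L^2_\sigma)(\F_0)$. For $a=(\xi,b)$, the symbols $|a|_p$, $|a|_{1,6}$ and $|a|_-$ stand for $|\xi|$ plus the norm of $b$ in $L^p$, in $W^{1,6}$ and in the dual of $H^1(\F_0;\R^3)$, respectively. A curve $a(t)=(\xi(t),b(t))$ determines $z=(q,Z)$ by
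\begin{equation}\label{z}
\dot q=\xi q,\qquad \partial_tZ=\Lambda(q,\xi)\circ Z,\qquad z(0)=(\mathrm{id},\mathrm{id}).
\end{equation}
Put $T_za=\Lambda(q,\xi)+Z_*b$, with $b$ extended by zero. This is an isomorphism from $\mc H$ onto $H_q$. If $a$ is smooth, then $u=T_za$ is a motion.

We have $(\partial_t+\Lambda\cdot\nabla)Z_*b=Z_*\partial_tb+(Z_*b)\cdot\nabla\Lambda$, and $u-\Lambda$ is tangent to $\partial\F_q$. An integration by parts in the term $(u-\Lambda)\cdot\nabla u$ therefore gives, for $\psi\in\mc V$,
\begin{equation}\label{forms}
\langle\A[u],T_z\psi\rangle=G_z(a',\psi)-S_z(a,\psi)+L_z(\xi,a,\psi).
\end{equation}
Here
\[
G_z(a,\psi)=\langle T_za,T_z\psi\rangle,\qquad S_z(a,\psi)=\int_{\F_q}T_za\otimes T_za:\nabla T_z\psi ,
\]
and $L_z$ is trilinear and contains no derivative of $b$. After pulling back by $Z$, the coefficients of these forms are smooth functions of $(q,Z,\nabla Z,\nabla^2Z)$. Thus, for $q\in\mc K$ and $Z$ bounded in $C^2$,
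\begin{equation}\label{bounds}
|G_z|\le C|a|_-|\psi|_{\mc V},\qquad |S_z|\le C|a|_{12/5}^2|\psi|_{1,6},\qquad |L_z|\le C|\xi||a|_2|\psi|_{\mc V}.
\end{equation}
The differences of the forms at $z$ and $\tilde z$ satisfy the same bounds with an extra factor $\dist(z,\tilde z)$, measured in $Q\times C^2$. Without the integration by parts, we also see that the last two terms of \eqref{forms} together are at most $C|a|_{\mc V}^2|\psi|_3$.

\medskip\noindent
\emph{Step 2: a Galerkin system with the repulsive potential.} Let $E_n\subset\mc V$ be increasing finite-dimensional spaces of smooth elements, with dense union, containing $a_0=T_{z(0)}^{-1}u_0$. For $0<\nu\le1$ we solve \eqref{z} together with $a(t)\in E_n$, $a(0)=a_0$ and
\begin{equation}\label{gal}
\rho(t;\psi):=\langle\A[u]-f,T_z\psi\rangle+d\widetilde W(q)\big[\xi[T_z\psi]\big]=-\nu(a,\psi)_{\mc V},\qquad\psi\in E_n .
\end{equation}
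This is an ordinary differential equation in $E_n\times Q\times C^2(\overline\Omega)$. Taking $\psi=a$ gives
\begin{equation}\label{galen}
\frac d{dt}\Big(\frac12\|u\|^2+\widetilde W(q)\Big)+\nu|a|_{\mc V}^2=\langle f,u\rangle .
\end{equation}
As $W(\mathrm{id})=\eps^2/2$ and $\eta$ is small, it follows that $\|u\|^2+2W(q)\le(M+2\eps)^2$. In particular $h(q)\ge h_*$. The solution therefore exists and is smooth on $[0,T+1]$. Uniformly in $n$ and $\nu$, the map $Z$ is bounded in every $C^j$, and $|a|_2+\nu\int|a|_{\mc V}^2\le C$.

We claim that, uniformly in $\nu$,
\[
\omega:=\sup_{|s-t|\le\kappa}|a(s)-a(t)|_-\to0\qquad\text{as }\kappa\to0,\ n\to\infty .
\]
For fixed $\psi\in E_j$ and $n\ge j$, the function $G_z(a,\psi)$ is uniformly H\"older continuous in time by \eqref{forms}--\eqref{gal}. Along any sequence with $|s-t|\to0$ and $n\to\infty$, we may assume that $a(s)-a(t)\rightharpoonup d$ in $\mc H$ and $z(t)\to z_\infty$. Then $G_{z_\infty}(d,\cdot)=0$, so $d=0$. The claim follows because weak convergence in $\mc H$ implies convergence in $|\cdot|_-$.

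\medskip\noindent
\emph{Step 3: averaging in time.} Let a bar denote the average over $s\in(t,t+\kappa)$ with a smooth weight $\kappa^{-1}\chi((s-t)/\kappa)$, where $0\le\chi\in C_c^\infty(0,1)$ and $\int\chi=1$. Take $\nu=\kappa^2$. Let $\Pi_n$ be the $\mc V$-orthogonal projection onto $E_n$. For $|\psi|_{\mc V}\le1$, equation \eqref{gal} gives
\[
|\overline{\rho(\cdot\,;\Pi_n\psi)}|\le C\nu(\nu\kappa)^{-1/2}=C\kappa^{1/2}.
\]
Integrating the term $G_z(a',\cdot)$ by parts in time gives
\[
|\overline{\rho(\cdot\,;\psi-\Pi_n\psi)}|\le C(\kappa)|\psi-\Pi_n\psi|_3 .
\]
The right-hand side tends to zero as $n\to\infty$, uniformly in $\psi$, by the compactness of $H^1\subset L^3$. We can thus choose $n=n(\kappa)\to\infty$ so that $\overline{\rho(\cdot\,;\psi)}=o(1)$. Here and below, $o(1)$ refers to $\kappa\to0$ and is uniform in $t\in[0,T]$ and in $\psi$.

Let $z^*=(q^*,Z^*)$ solve \eqref{z} with $\bar\xi$ in place of $\xi$. These equations are linear in $\xi$, and $\int_0^t(\bar\xi-\xi)=O(\kappa)$. An integration by parts and Gronwall's lemma give $\dist(z^*(t),z(t))\le C\kappa$. The required motion will be $(q^*,v)$ with $v=T_{z^*}\bar a$. The bounds on $h(q^*)$ and $\|v\|$ hold for small $\kappa$.

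Fix $t$, write $z^*=z^*(t)$, and let $\vp=T_{z^*}\psi$ with $|\psi|_{1,6}\le1$. We compare the terms of \eqref{forms} for $v$ with their averages for $u$. Writing $a'(s)=\partial_s(a(s)-a(t))$ and integrating by parts, we get from \eqref{bounds}
\[
G_{z^*}(\bar a',\psi)-\overline{G_z(a',\psi)}=\overline{(G_{z^*}-G_z)(a',\psi)}=O(\omega).
\]
Since $|\xi(s)-\bar\xi(t)|\le2\omega$,
\[
L_{z^*}(\bar\xi,\bar a,\psi)-\overline{L_z(\xi,a,\psi)}=O(\kappa+\omega).
\]
By interpolation, $|a|_{12/5}^2\le C|a|_{\mc V}^{1/2}$, and the average of this is at most $C(\nu\kappa)^{-1/4}=C\kappa^{-3/4}$. Therefore
\[
\overline{S_z(a,\psi)}=S_{z^*}(\bar a,\psi)+\int_{\F_{q^*}}\Sigma:\nabla\vp+O(\kappa^{1/4}),\qquad
\Sigma=\overline{(T_{z^*}a-v(t))\otimes(T_{z^*}a-v(t))}\ge0 .
\]
Adding these relations and applying Lemma \ref{l:barrier}, we find, for all $\vp\in H_{q^*}$ with bounded $\DD\vp$,
\begin{equation}\label{pre}
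\langle\A[v]-f,\vp\rangle\le\Big(\int_{\F_{q^*}}\tr\Sigma+2\widetilde W(q^*)\Big)\st(\vp)+(\eta+o(1))\|\vp\|_{1,6}.
\end{equation}

Next, $\|v\|^2+\int_{\F_{q^*}}\tr\Sigma\le\overline{\|u\|^2}+O(\kappa)$ and $\langle f,u\rangle-\langle f,v\rangle=O(\kappa+\omega)$. Hence \eqref{galen} yields
\[
\frac12\|v\|^2+\frac12\int_{\F_{q^*}}\tr\Sigma+\widetilde W(q^*)\le\frac12\|u_0\|^2+\widetilde W(\mathrm{id})+\int_0^t\langle f,v\rangle+o(1).
\]
At $t=0$ this turns the weak convergence $v(0)\rightharpoonup u_0$ into strong convergence. For all $t$ it shows that the bracket in \eqref{pre} is at most $2m(t)-\eps^2/2$. This proves \eqref{m}. We now fix a small $\kappa$ and write $q$ for $q^*$. By \eqref{korn} and the choice of $\eta$,
\begin{equation}\label{dual}
\langle\A[v]-f,\vp\rangle\le2m(t)\,\st(\vp)+\tfrac\delta2\|\vp\| .
\end{equation}

\medskip\noindent
\emph{Step 4: the stress.} Fix $t$. Let $\mc C\subset H_{q(t)}$ be the convex hull of the fields $-m(t)\PP\dv R_0$, with $R_0$ elementary. Suppose that $\vp\in H_{q(t)}$ and that $\sup_{w\in\mc C}\langle w,\vp\rangle=2m(t)s$ is finite. For each unit vector $e$, the distribution $s-e\cdot\DD\vp\,e$ is then nonnegative on squares of test functions, and hence nonnegative. As $\tr\DD\vp=0$, it follows that $\DD\vp$ is bounded and $\st(\vp)\le s$. By \eqref{dual} and the Hahn--Banach theorem,
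\[
\dist(\A[v]-\PP f,\mc C)=\sup_{\|\vp\|\le1}\Big(\langle\A[v]-f,\vp\rangle-\sup_{w\in\mc C}\langle w,\vp\rangle\Big)\le\frac\delta2 .
\]
So \eqref{sub} holds at time $t$, with strict inequality, for some convex combination. The same combination works at nearby times. Compactness of $[0,T]$ completes the proof. \qed

\section{Connecting shear flows of equal energy}\label{s:shear}

This section concerns the fluid alone, in $\R^3$. Let $\T=\R/\mathbb Z$, and let $\langle\cdot\rangle$ denote the mean over $\T$. Put
\[
\|g\|_*=\limsup_{L\to\infty}\ \sup_{y\in\R^3}\Big(\frac1{|B_L|}\int_{B_L(y)}|g|^2\Big)^{1/2}.
\]
A \emph{process} is a field $U=\curl A$ on $[0,S]\times\R^3$ together with a pressure $P$. Both $A$ and $P$ are smooth in $y$, piecewise smooth in the time $s$, and bounded with all their derivatives, and $A$ is continuous in $s$. The \emph{cost} of the process is
\[
\int_0^S\|\partial_sU+U\cdot\nabla U+\nabla P\|_*\,ds .
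\]
Let $d(U,U')$ be the infimum of the costs of processes from $U$ to $U'$. It satisfies the triangle inequality and is invariant under rotations and under dilations of $y$. Fast linear interpolation, which we call a \emph{jump}, and time reversal give
\begin{equation}\label{d}
d(U,U')\le\|U-U'\|_*,\qquad d(U,U')=d(-U',-U).
\end{equation}
A \emph{shear flow} is a field $U(k\cdot y)$, where $k\ne0$, $U:\T\to k^\perp$ is smooth and $\langle U\rangle=0$. It is a steady Euler flow.

\begin{Proposition}\label{p:shear}
If two shear flows $U(k\cdot y)$ and $U'(k'\cdot y)$ satisfy $\langle|U|^2\rangle=\langle|U'|^2\rangle$, then $d(U,U')=0$.
\end{Proposition}

\subsection{Stirring}\label{ss:stir}

Suppose that a flow $b+\theta e$, with $b\perp e$, is invariant in the direction of the unit vector $e$. Then $\theta$ is a passive scalar. Let $b(s,y)$, $0\le s\le1$, be a planar field with a periodic stream function that vanishes at $s=0$ and $s=1$. Transport $\theta$ by the slow field $\epsilon b(\epsilon s,y)$. The residual is $O(\epsilon^2)$ during a time $1/\epsilon$, so the cost tends to zero with $\epsilon$. The vector potentials remain bounded, because transport by a planar field $b$ reads
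\begin{equation}\label{pot}
\partial_s(\theta e)=\curl(b\times\theta e).
\end{equation}
By Lemma \ref{l:stir}, we can in this way carry out any rearrangement of $\theta$ within each rectangle of a periodic array, up to a small error in $L^2$. Nothing changes outside the rectangles. The same can be done in a frame moving with constant velocity.

We record one instance. Let $k,\ell$ be linearly independent, $e=k\times\ell/|k\times\ell|$, and let $\theta\in C^\infty(\T)$ have mean zero. Stirring in the coordinates $(\sigma,\sigma')=(k\cdot y,\ell\cdot y)$ gives a process
\begin{equation}\label{turn}
\text{from}\quad\theta(k\cdot y)e\quad\text{to}\quad\Theta(k\cdot y,\ell\cdot y)e,
\end{equation}
with $\Theta(\sigma,\sigma')$ as close as we like to $\theta(\sigma')$ in $L^2(\T^2)$. The potential is periodic in $(\sigma,\sigma')$ and depends smoothly on $(k,\ell)$. The function $\Theta$ does not depend on $(k,\ell)$, and the residual is $O(\epsilon^2)$ locally uniformly in $(k,\ell)$.

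\subsection{Proof of Proposition \ref{p:shear}}

Until the last step we take $k=k'=e_1$. We write a velocity in $e_1^\perp$ as $Xe_2+Ye_3$. The \emph{law} of a profile $U$ is the image of the Lebesgue measure on $\T$ under $U$. We denote the quadratic Wasserstein distance by $W_2$. By \eqref{d}, $d$ extends continuously to mean-zero profiles in $L^2(\T)$.

\medskip\noindent
\emph{Step 1: $d(U,U')$ is at most the $W_2$ distance of the laws.} By approximation, we may assume that both profiles are constant on the intervals of a fine uniform partition. The $W_2$ distance is then attained by a permutation of the intervals. It thus suffices to exchange two adjacent layers at arbitrarily small cost. In the union of these layers the flow has the form $c+\theta(y_1)e$, where $c,e\in e_1^\perp$ and $e$ is parallel to the difference of the two velocities. We smooth the profile, keeping this form in the two layers. We then stir $\theta$ inside them, in the frame moving with velocity $c$, until it is close to the exchanged profile.

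Consequently $d$ is a $W_2$-continuous function of mean-zero laws. For probability measures $\mu,\mu'$ on $e_1^\perp$ with finite second moments and the same mean, write $\mu\lto\mu'$ if $d=0$ for the centered measures. This relation is transitive and $W_2$-closed. By \eqref{d}, $\mu\lto\mu'$ if and only if $-\mu'\lto-\mu$, where $-\mu$ is the image of $\mu$ under $U\mapsto-U$.

\medskip\noindent
\emph{Step 2: if $\mu\lto\mu'$, then $\gamma\mu+(1-\gamma)\mu''\lto\gamma\mu'+(1-\gamma)\mu''$ for all $\mu''$ and $0<\gamma<1$.} We may assume that $\gamma$ is rational and that the mixtures have mean zero. Let $c$ be the mean of $\mu$. Take a process $(A,P)$ of small cost between smooth profiles $V,V'$ whose laws are close to the centered $\mu,\mu'$. For a large integer $L$ with $\gamma L\in\mathbb N$, choose a shear flow $\bar U(y_1)$ of period $L$ that equals $c+V(y_1)$ on $(0,\gamma L)$ and has a law close to $\mu''$ on $(\gamma L,L)$. Let $\chi(y_1)$ be an $L$-periodic cutoff, supported in $(0,\gamma L)$ modulo $L$ and equal to one on $(1,\gamma L-1)$, with derivatives bounded independently of $L$. Consider
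\[
\bar U(y_1)+\curl\Big[\chi(y_1)\big(A(s,y-cs)-A(0,y-cs)\big)\Big],
\]
with pressure $\chi P(s,y-cs)$. Where $\chi=1$, this is a Galilean transform of the given process. Outside the support of $\chi$ it is steady. The remaining layers contribute $O(L^{-1/2})$ to the cost. Up to a jump of the same size, the result is $\bar U$ with $V$ replaced by $V'$. A dilation restores the period one.

\medskip\noindent
\emph{Step 3: reflection.} Let $\check\mu$ be the image of $\mu$ under $(X,Y)\mapsto(-X,Y)$. Let $\alpha_r$ be the law of $r\cos2\pi y_1$, where $r>0$. We claim that
\begin{equation}\label{refl}
\mu\lto\check\mu\qquad\text{if $\mu$ has mean zero and its $X$-marginal is }\alpha_r .
\end{equation}
We first show that $\mu\lto\frac12(\mu+\check\mu)$. We may assume that $\mu$ is the law of $(r\cos2\pi y_1,\theta_0(y_1))$ with $\theta_0$ smooth. Indeed such laws are dense, since on each short interval $\theta_0$ can be made to run through the conditional law of $Y$.

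Let $\chi:\T\to[0,1]$ be smooth, with $\chi(0)=0$ and $\chi=1$ outside $(-\eta,\eta)$. Put
\[
\psi=\frac r{2\pi}\chi(y_2/L)\sin2\pi y_1,\qquad b=(-\partial_2\psi,\partial_1\psi,0).
\]
Then $\|b-r\cos(2\pi y_1)e_2\|_*\le C\sqrt\eta+O(1/L)$. Since $\Delta\psi=-4\pi^2\psi+O(L^{-2})$,
\[
b\cdot\nabla b=\nabla\big(\tfrac12|b|^2+2\pi^2\psi^2\big)+O(L^{-2}).
\]
We jump to $b+\theta_0e_3$, let $b$ transport the third component during a time $SL$, and jump from $b$ back to $r\cos(2\pi y_1)e_2$. The potentials are bounded by \eqref{pot}. As $L\to\infty$, the total cost is at most $C\sqrt\eta+o(1)$. The result has the form
\[
r\cos(2\pi y_1)e_2+\Theta(y_1,y_2/L)e_3,
\]
where $\Theta$ does not depend on $L$. By a small jump we make the second component constant on thin layers that fill almost all of the period. In each such layer we stir the third component, in the moving frame, into a function of $y_1$. In this way we reach shear flows whose laws are arbitrarily close to the joint law of $(r\cos2\pi y_1,\Theta)$ on $\T^2$.

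We compute this law as $\eta\to0$. In the variables $(y_1,z)=(y_1,y_2/L)$ and the time $s/L$, the flow of $b$ preserves the area on $\T^2$ and the function $\chi(z)\sin2\pi y_1$. Outside the strip $|z|<\eta$, a particle keeps $y_1$ fixed and has the velocity $\dot z=X=r\cos2\pi y_1$. Almost no particle reaches $z=0$. A particle that leaves the strip therefore does so on the side where it entered, with the same value of $\sin2\pi y_1$ and with $X$ reversed. The mean time spent in the strip is $2\eta S$. Hence, as $\eta\to0$, the final value of $X$ converges in measure to that of a billiard in $0<z<1$. For uniformly distributed $z$, this billiard makes an odd number of reflections with probability $p_S(X)=\dist(S|X|,2\mathbb Z)$. We obtain
\[
\mu\lto(1-p_S)\mu+p_S\check\mu .
\]
Since $\alpha_r$ has a density, the right-hand side tends to $\frac12(\mu+\check\mu)$ as $S\to\infty$, by the Riemann--Lebesgue lemma. Thus $\mu\lto\frac12(\mu+\check\mu)$. Applying this to $-\check\mu$ and reversing time gives $\frac12(\mu+\check\mu)\lto\check\mu$. This proves \eqref{refl}.

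\medskip\noindent
\emph{Step 4: binary collisions.} Let $\mu$ have compact support and mean zero, and let its $X$-marginal $\mu_X$ be even with bounded density. For large $r$ and small $\gamma>0$ we have $\gamma\mu_X\le\alpha_r$. The measure $\pi=(\alpha_r-\gamma\mu_X)\otimes\delta_0$ satisfies $\check\pi=\pi$. By \eqref{refl}, $\gamma\mu+\pi\lto\gamma\check\mu+\pi$. The part $\pi$ is unchanged and can be used again. Applying Step 2 $j$ times, we get
\[
\frac{j\gamma\mu+\pi}{j\gamma+1-\gamma}\lto\frac{j\gamma\check\mu+\pi}{j\gamma+1-\gamma}.
\]
Letting $j\to\infty$ gives $\mu\lto\check\mu$. By closedness this also holds for centered measures with two atoms of equal mass. In other words,
\[
\tfrac12\big(\delta_{(X_1,Y_1)}+\delta_{(X_2,Y_2)}\big)\lto\tfrac12\big(\delta_{(X_2,Y_1)}+\delta_{(X_1,Y_2)}\big).
\]
By Step 2 we may permute the $X$-values of any finite collection of equal atoms. By approximation, $\mu\lto\mu_X\otimes\mu_Y$ for every $\mu$. This holds with respect to any pair of orthogonal axes in $e_1^\perp$.

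\medskip\noindent
\emph{Step 5: conclusion.} Let $\mu$ be the law of $U$. Replace it by the product of its marginals, turn the axes by $\pi/4$, and repeat. After $j\ge1$ turns we have a product of two laws. Each is the law of $2^{-j/2}$ times a signed sum of $2^j$ independent variables, half of them distributed as $X$ and half as $Y$. By the central limit theorem, these products converge in $W_2$ to the centered isotropic Gaussian $\mc N$ with second moment $\langle|U|^2\rangle$. So $\mu\lto\mc N$. If $\mu'$ is the law of $U'$, then likewise $-\mu'\lto\mc N$, that is, $\mc N\lto\mu'$.

By rotation and dilation, this proves the proposition whenever $k=k'$. If $k$ and $k'$ are linearly independent, we pass from $U$ to a flow $\theta(k\cdot y)e$ with $e\perp k,k'$, then to $\theta(k'\cdot y)e$ by \eqref{turn}, and then to $U'$. If they are parallel, we go through a third wave vector. \qed

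\section{Construction of smooth solutions}\label{s:smooth}

\subsection{Waves on a given motion}

Fix a motion $(q,v)$ and write $D_t=\partial_t+v\cdot\nabla$. If $w(t)$ is divergence-free and compactly supported in the fluid, then $v+w$ has the same body motion as $v$, and
\[
\A[v+w]=\A[v]+\PP\mc N[w],\qquad\mc N[w]=D_tw+w\cdot\nabla v+w\cdot\nabla w .
\]
A \emph{wave} at time $t$ consists of a smooth phase $\Phi(x)$ with $\nabla\Phi\ne0$ and a smooth profile $U(x,\sigma)=\theta(x,\sigma)b(x)$, $\sigma\in\T$. We require that $b\ne0$, $b\cdot\nabla\Phi=0$, $\langle\theta\rangle=0$, and that $\theta$ has compact support in $\F_{q(t)}\times\T$. The \emph{amplitude} of the wave is $\langle|U|^2\rangle^{1/2}$. Its \emph{realization} at frequency $\lambda$ is
\[
w^\lambda=\lambda^{-1}\curl\big[B(x,\lambda\Phi)\big]=U(x,\lambda\Phi)+O(\lambda^{-1}),\qquad B=|\nabla\Phi|^{-2}\,\partial_\sigma^{-1}U\times\nabla\Phi ,
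\]
where $\partial_\sigma^{-1}$ is the mean-zero primitive. For a smooth family of waves with $D_t\Phi=0$, the terms of order $\lambda$ in $\mc N[w^\lambda]$ vanish, and
\begin{equation}\label{wkb}
\mc N[w^\lambda]=\Big[D_tU+U\cdot\nabla v+\dv_x(U\otimes U)+\partial_\sigma(\Gamma U)\Big](t,x,\lambda\Phi)+O(\lambda^{-1}).
\end{equation}
Here $\Gamma=\nabla\Phi\cdot\curl_xB=-\partial_\sigma^{-1}\dv_xU$.

A \emph{path} between waves at times $t_0<t_1$ is a family of fields $w^\lambda(t)$, defined for all large $\lambda$, that equal the realizations of the two waves at $t_0$ and $t_1$. These fields are divergence-free, compactly supported in the fluid, smooth in $x$, and continuous and piecewise smooth in $t$. The \emph{cost of the path relative to a stress $R$} is
\[
\limsup_{\lambda\to\infty}\int_{t_0}^{t_1}\big\|\PP\big(\mc N[w^\lambda]-\dv R\big)\big\|\,dt .
\]

\begin{Lemma}\label{l:step}
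Let $e$ be a unit vector, and let $\theta_0=a_0(x)\vartheta(x,\sigma)$ with $a_0\in C_c^\infty(\F_{q(t_0)})$, $\vartheta$ smooth, $\langle\vartheta\rangle=0$ and $\langle\vartheta^2\rangle=1$. Let $X_t$ be the flow of $v$ starting at time $t_0$. For small $\tau>0$ there is a wave at time $t_0+\tau$ with the following properties.
\begin{itemize}
\item[(i)] Its amplitude $a_1$ satisfies
\begin{equation}\label{amp}
a_1^2\circ X_{t_0+\tau}=a_0^2-\tau\Big(2a_0^2\,e\otimes e:\nabla v(t_0)+\partial_e\langle\theta_0^3\rangle\Big)+O(\tau^2a_0^2).
\end{equation}
\item[(ii)] Any wave at time $t_0$, with amplitude $a$, is joined to it by a path whose cost relative to $a_0^2\,e\otimes e$ is at most $\|a-|a_0|\|_{L^2}+C\tau^2$.
\end{itemize}
The constants and the admissible size of $\tau$ depend only on the motion, on bounds for finitely many derivatives of $a_0$ and $\vartheta$, and on the distance from the support of $a_0$ to the boundary. They do not depend on the wave in (ii).
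\end{Lemma}

\begin{proof}
\emph{Evolution of the new wave.} Choose a unit vector $k\perp e$ and let $\Phi(t,X_t(x))=k\cdot x$. Put
\[
G=\partial_e\big(\theta_0^2-a_0^2\big)-\partial_\sigma\big(\theta_0\,\partial_\sigma^{-1}\partial_e\theta_0\big),\qquad
\theta(t,X_t(x),\sigma)=\theta_0(x,\sigma)-(t-t_0)G(x,\sigma).
\]
Let $b(t,X_t(x))$ be the orthogonal projection of $e-(t-t_0)(e\cdot\nabla v)(t_0,x)$ onto the plane normal to $\nabla\Phi(t,X_t(x))$. At $t=t_0$ we have $D_tb+e\cdot\nabla v=\beta(x)k$ for some smooth $\beta$. The bracket in \eqref{wkb} for $U=\theta b$ therefore equals
\[
\dv(a_0^2\,e\otimes e)+\beta\,\theta\,\nabla\Phi+O(t-t_0).
\]
Up to $O(\lambda^{-1})$, the middle term is the gradient of the compactly supported function $\lambda^{-1}\beta\,(\partial_\sigma^{-1}\theta)(t,x,\lambda\Phi)$, which $\PP$ annihilates. So this family of waves has cost $O(\tau^2)$.

We have $|G|\le C|a_0|$ and $|b|^2=1-2(t-t_0)e\otimes e:\nabla v+O(\tau^2)$. An integration by parts in $\sigma$ gives
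\[
\langle\theta_0G\rangle=\tfrac23\partial_e\langle\theta_0^3\rangle-\tfrac16\partial_e\langle\theta_0^3\rangle=\tfrac12\partial_e\langle\theta_0^3\rangle .
\]
These facts prove \eqref{amp}.

\smallskip
\emph{Conversion of the old wave.} Let the given wave have phase $\hat\Phi$ and profile $\hat\theta\hat b$, where we may assume $|\hat b|=1$. We convert it into $\theta_0(x,\lambda k\cdot x)e$ in a time $O(1/\lambda)$. We do this first as if $v$ were zero.

Cover the supports of both profiles, up to a set of small measure, by finitely many small disjoint cubes $D_j\Subset\F_{q(t_0)}$ with centers $x_j$. Put
\[
\theta_j=\hat\theta(x_j,\cdot),\qquad \ell_j=\hat b(x_j)\times\nabla\hat\Phi(x_j),\qquad
n_j(x)=\frac{\nabla\hat\Phi(x)\times\ell_j}{|\nabla\hat\Phi(x)\times\ell_j|},
\]
so that $n_j(x_j)=\hat b(x_j)$. Choose a smooth mean-zero $\theta_j'$ with the same $L^2(\T)$ norm as $\theta_j$, at distance $|a(x_j)-|a_0(x_j)||$ from $\theta_0(x_j,\cdot)$. A multiple of $\vartheta(x_j,\cdot)$ has these properties. In $D_j$ we pass through the following states, written to leading order:
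\begin{align*}
\hat\theta(x,\lambda\hat\Phi)\hat b(x)&\ \xrightarrow{\ 1\ }\ \theta_j(\lambda\hat\Phi)n_j(x)\ \xrightarrow{\ 2\ }\ \Theta_j(\lambda\hat\Phi,\lambda\ell_j\cdot x)n_j(x)\ \xrightarrow{\ 3\ }\ \theta_j(\lambda\ell_j\cdot x)n_j(x_j)\\
&\ \xrightarrow{\ 4\ }\ \theta_j'(\lambda k\cdot x)e\ \xrightarrow{\ 5\ }\ \theta_0(x,\lambda k\cdot x)e .
\end{align*}
Arrow 2 is the process \eqref{turn} for the wave vectors $(\nabla\hat\Phi(x),\ell_j)$, evaluated at $(\sigma,\sigma')=(\lambda\hat\Phi,\lambda\ell_j\cdot x)$. Arrow 4 is a process given by Proposition \ref{p:shear}, evaluated at $y=\lambda x$. In both cases time is sped up by the factor $\lambda$. If $A$ and $P$ are the potential and the pressure, we use the velocity $\lambda^{-1}\curl(\chi_jA)$ and the pressure $\chi_jP$, where $\chi_j\in C_c^\infty(D_j;[0,1])$. The final states of the processes are steady, so we can give them the same duration in all cubes. Arrows 1, 3 and 5 are linear interpolations over a time $\lambda^{-2}$, made simultaneously in the whole fluid domain.

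As $\lambda\to\infty$, an interpolation costs at most the $L^2$ distance between its ends. That distance is computed by averaging over the phases. A process costs at most $|D_j|^{1/2}$ times its cost in Section \ref{s:shear}, plus $C_j|D_j\cap\{\chi_j\ne1\}|^{1/2}$, where $C_j$ depends on the process but not on $\chi_j$. For arrow 2 we use here the uniform bound on the residual in \eqref{turn}. We choose first the cubes, then the finitely many processes, and then the cutoffs. The total cost is then at most $\|a-|a_0|\|_{L^2}+\tau^2$, the first term coming from arrow 5.

Finally we restore $v$. The field $\tilde w$ and the pressure $\tilde p$ just constructed satisfy $|\tilde w|\le C$ and
\[
\int\big(\|\partial_t\tilde w\|_{L^\infty}+\|\nabla\tilde w\|_{L^\infty}+\|\nabla\tilde p\|_{L^\infty}\big)\,dt\le C,
\]
with $C$ independent of $\lambda$. Replace them by $w=(X_t)_*\tilde w$ and $\tilde p\circ X_t^{-1}$. We have $D_tw=(X_t)_*\partial_t\tilde w+w\cdot\nabla v$, and $X_t=\mathrm{id}+O(1/\lambda)$ in $C^2$ during the conversion. The cost therefore changes by $O(1/\lambda)$. Since $\Phi$ is transported by $X_t$, the final field is within $O(1/\lambda)$ of the realization of the new wave at that time. One more interpolation joins the two.
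\end{proof}

The cubic term in \eqref{amp} is an energy flux that we are free to choose. We use it to carry the stored energy to the place where it is needed.

\begin{Lemma}\label{l:move}
Let a wave at time $t_0$ have amplitude $a$, let $0\le a^*\in L^2(\F_{q(t_0)})$, and let $\delta>0$. For every sufficiently small $\kappa>0$ there is a path on $[t_0,t_0+\kappa]$ from this wave to a wave whose amplitude is within $\delta$ of $a^*$ in $L^2$. Its cost relative to the zero stress is at most $\big|\|a\|_{L^2}-\|a^*\|_{L^2}\big|+\delta$.
\end{Lemma}

\begin{proof}
Let $\eta>0$ be small. Choose nonnegative $\alpha_0,\alpha_1\in C_c^\infty(\F_{q(t_0)})$ with equal $L^2$ norms such that
\[
\|\alpha_1-a^*\|_{L^2}\le\eta,\qquad\|\alpha_0-a\|_{L^2}\le\big|\|a\|_{L^2}-\|a^*\|_{L^2}\big|+3\eta .
\]
The fluid domain is connected, so $\alpha_0^2-\alpha_1^2=\dv J$ for some $J\in C_c^\infty(\F_{q(t_0)})$. Let $\zeta\in C_c^\infty(\F_{q(t_0)};[0,1])$ equal one near the supports of $\alpha_0$, $\alpha_1$ and $J$. For a large integer $n$ define
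\[
\rho_0=\alpha_0^2+\eta^2\zeta^2,\qquad\rho_{j+1}=\rho_j-\frac1n\partial_iJ_i\qquad(0\le j<3n),
\]
where $i=i(j)$ runs cyclically through $1,2,3$ and is not summed. Then $\rho_{3n}=\alpha_1^2+\eta^2\zeta^2$. For large $n$ we have $\rho_j\ge\eta^2\zeta^2/2$ and $\rho_j\le2\rho_{j+1}$, and the functions $\sqrt{\rho_j}$ form a bounded set in $C_c^\infty$.

We apply Lemma \ref{l:step} $3n$ times, with $\tau=\kappa/(3n)$, $e=e_i$, $a_0=\sqrt{\rho_j}$ and
\[
\langle\vartheta^3\rangle=\frac{3J_i}{\kappa\rho_j^{3/2}}\qquad(\text{zero off the support of }J).
\]
To construct $\vartheta$, take $g\in C^\infty(\T)$ supported in $(0,\frac12)$, with $\langle g\rangle=0$, $\langle g^2\rangle=1$, and $\langle g^3\rangle$ larger than twice the supremum of the modulus of the required moments. Put
\[
\vartheta=\sqrt s\,g(\sigma)-\sqrt{1-s}\,g(\sigma+\tfrac12).
\]
Its third moment is $(s^{3/2}-(1-s)^{3/2})\langle g^3\rangle$, and this determines $s=s(x)\in(0,1)$ smoothly. For fixed $\kappa$, all bounds are uniform in $j$ and $n$.

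Since $\tau\partial_i\langle\theta_0^3\rangle=\partial_iJ_i/n$, formula \eqref{amp} shows that the amplitude after step $j$ is within $C\tau+C_\kappa\tau^2$ of $\sqrt{\rho_{j+1}}$, where $C$ does not depend on $\kappa$ or $n$. Also $\|\dv(\rho_je_i\otimes e_i)\|\le C$. The total cost is thus at most
\[
\|a-\sqrt{\rho_0}\|_{L^2}+C\kappa+C_\kappa/n .
\]
We choose first $\eta$, then $\kappa$, and then $n$.
\end{proof}

\begin{Proposition}\label{p:real}
Let $(q,v)$ be a motion, and let $m\ge m_0>0$ be a Lipschitz function on $[0,T]$. Suppose that on each closed interval of a finite partition we have $R=m(t)R_i(x)$, where $R_i$ is one elementary stress supported in the fluid. For every $\delta>0$ there is a smooth divergence-free $w$, compactly supported in the fluid, such that $\|w(0)\|\le\sqrt{2m(0)}+\delta$ and
\[
\int_0^T\big\|\PP(\mc N[w]-\dv R)\big\|\le\delta+\sqrt{\frac2{m_0}}\int_0^T\Big|m'+\int R:\nabla v\Big| .
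\]
\end{Proposition}

\begin{proof}
Refine the partition into $O(1/\tau)$ intervals $[t_j,t_{j+1}]$ of length at most $\tau$. Start from any wave whose amplitude has norm $\sqrt{2m(0)}$. Suppose that we have reached a wave with amplitude $a^j$ at time $t_j$, and that $R=m\,a^2e\otimes e$ on $[t_j,t_{j+1}]$. We apply Lemma \ref{l:move} with $a^*=\sqrt{m(t_j)}\,|a|$, accuracy $\tau^2$, and a duration smaller than both $\tau^2$ and $t_{j+1}-t_j$. On the rest of the interval we apply Lemma \ref{l:step} with $a_0=\sqrt{m(t_j)}\,a$ and $\vartheta=\sqrt2\sin2\pi\sigma$. The cost on $[t_j,t_{j+1}]$ relative to $R$ is at most
\[
\Big|\|a^j\|_{L^2}-\sqrt{2m(t_j)}\Big|+C\tau^2\le\frac{\big|\|a^j\|_{L^2}^2-2m(t_j)\big|}{\sqrt{2m_0}}+C\tau^2 .
\]
Integrating \eqref{amp} in space gives
\[
\|a^{j+1}\|_{L^2}^2-2m(t_{j+1})=-2\int_{t_j}^{t_{j+1}}\Big(m'+\int R:\nabla v\Big)+O(\tau^2).
\]
The constants are uniform in $j$, because only finitely many $R_i$ occur and the constants of Lemma \ref{l:step} do not depend on the incoming wave. We sum over $j$, take $\tau$ small, and then take $\lambda$ large. A mollification in time makes $w^\lambda$ smooth and changes both estimates arbitrarily little.
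\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By density we may assume that $f\in C_c^\infty((0,T)\times\Omega)$. Take $(q,v)$, $m$ and $R$ from Proposition \ref{p:sub}, with $\delta$ to be chosen. Put $r=\A[v]+\PP\dv R-\PP f$. Differentiating \eqref{m} gives
\begin{equation}\label{mbal}
\Big|m'+\int R:\nabla v\Big|=|\langle r,v\rangle|\le\delta(M+3\eps).
\end{equation}

We first arrange that only one elementary stress acts at a time. On an interval $I$ of the partition, split $\T$ into arcs of lengths $\gamma_i$, with indicator functions $\mathbf 1_i$. Let $g_i$ be a mollification of $\mathbf 1_i$, let $B_i$ be periodic with $B_i''=g_i-\gamma_i$, and let $\chi(t)\in[0,1]$ be a smooth cutoff supported in the interior of $I$. Apply Lemma \ref{l:kin}, for all the intervals together, with
\[
z_i=-\chi\,m\,\PP\dv R_i,\qquad\beta_i(t)=n^{-2}B_i(nt).
\]
This gives motions $(q^n,v^n)$ with $v^n(0)=v(0)$. As $n\to\infty$, $q^n\to q$ uniformly, and $\nabla v^n\to\nabla v$ uniformly on the supports of the $R_i$. Define a Lipschitz function $m^n$ with $m^n(0)=m(0)$, and a stress $R^n$, by
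\[
(m^n)'=m'-m\sum_i\big(\mathbf 1_i(nt)-\gamma_i\big)\int R_i:\nabla v,\qquad R^n=m^n(t)\sum_i\mathbf 1_i(nt)R_i .
\]
Then $m^n\to m$ uniformly, and
\[
(m^n)'+\int R^n:\nabla v^n=m'+\int R:\nabla v+o(1).
\]
Lemma \ref{l:kin} with $F=f-\dv R^n$ gives
\[
\|\A[v^n]+\PP\dv R^n-\PP f\|\le\|r\|+m\sum_i\big|(\mathbf 1_i-\gamma_i)(nt)-\chi(t)(g_i-\gamma_i)(nt)\big|\,\|\dv R_i\|+o(1).
\]
We take $g_i$ close to $\mathbf 1_i$ and $\chi$ close to $1$ in $L^1$, and then $n$ large. The time integral of the left-hand side is then at most $\delta(T+1)$, and $m^n\ge\eps^2/8$.

We now apply Proposition \ref{p:real} to $(q^n,v^n)$ and $R^n$, and use \eqref{mbal}. This gives a motion $(q^n,\tilde u)$, $\tilde u=v^n+w$, with
\[
\int_0^T\|\A[\tilde u]-\PP f\|\le C\delta,\qquad\|\tilde u(0)-u_0\|\le\sqrt2\,\eps+C\delta,\qquad h(q^n)\ge\tfrac23h_* ,
\]
where $C$ depends only on $T$, $M$ and $\eps$.

To correct the initial velocity, extend $u_0-\tilde u(0)$ to a smooth family $z(t)\in V_{q^n(t)}$. Choose $\beta$ supported in a short interval $[0,\kappa]$, with
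\[
\beta(0)=0,\qquad\beta'(0)=1,\qquad|\beta'|\le1,\qquad\int|\beta''|\le1+\delta .
\]
For small $\delta$ and then small $\kappa$, Lemma \ref{l:kin} gives a motion $u$ with $u(0)=u_0$, $h\ge h_*/2$ and
\[
\int_0^T\|\A[u]-\PP f\|\le2\eps .
\]
By Lemma \ref{l:force} there is a smooth $g$ with $\A[u]=\PP g$ and $\|g-f\|_{L^1L^2}\le3(\inf\vr)^{-1/2}\eps$. Replacing $\eps$ by a fixed multiple of itself, which depends only on the densities, we obtain the theorem. \qed

\section{Weak-strong stability and generic well-posedness}\label{s:wsu}

A \emph{reference solution} is a motion $(q^*,v)$ on $[0,T]$ that solves \eqref{fluid}--\eqref{body} with a force $g\in C^\infty([0,T]\times\overline\Omega)$, and whose velocity is smooth on all of $[0,T]\times\Omega$ and vanishes near $\partial\Omega$. Thus it satisfies the no-slip conditions. By Theorem \ref{thm:main} and Lemmas \ref{l:force} and \ref{l:noslip}, the data $(v(0),g)$ of reference solutions are dense in $H_0\times L^1(0,T;L^2(\Omega))$.

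\subsection{Relative energy estimate}

The next estimate is a quantitative form of the weak-strong uniqueness argument in \cite{CKNRT}.

\begin{Proposition}\label{p:stab}
Given a reference solution and $K>0$, there are $C,r>0$ with the following property. Consider, on $[0,S)$ with $S\le T$, either a measure-valued solution with $\int_0^Sk\le K$, in which case we put $\nu=0$, or a Leray--Hopf solution with viscosity $\nu$. If
\[
\Delta:=\|u_0-v(0)\|+\|f-g\|_{L^1(0,T;L^2(\Omega))}+\sqrt\nu\le r,
\]
then for a.a.\ $t<S$
\[
\dist(q(t),q^*(t))^2+\int_\Omega\langle Y_{t,x};|U-v|^2\rangle+\D(t)\le C\Delta^2 .
\]
\end{Proposition}

\begin{proof}
As long as $q$ stays in a fixed small neighborhood of $q^*$, write $q=e^zq^*$ with $z(t)\in\mc R^N$. Then $z$ is Lipschitz, $z(0)=0$, and
\[
|\dot z|\le C\big(|z|+|\xi[u]-\xi[v]|\big).
\]
The field $\vp=(\Psi_{q^*,z})_*v$ is a test function along $q$, also in the viscous case. It is a smooth function of $(t,z,x)$ that equals $v$ at $z=0$. Hence, uniformly in $\Omega$,
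\[
\vp=v+O(|z|),\qquad\partial_t\vp+\vp\cdot\nabla\vp=\partial_tv+v\cdot\nabla v+O(|z|+|\dot z|).
\]
The field $\partial_tv+v\cdot\nabla v-g$ is smooth and is annihilated by $\PP_{q^*}$. By \eqref{proj},
\begin{equation}\label{res}
\|\PP_q(\partial_t\vp+\vp\cdot\nabla\vp-g)\|\le C(|z|+|\dot z|).
\end{equation}

Define the relative energy
\[
\mc E=\frac12\int_\Omega\vr_q\langle Y;|U-\vp|^2\rangle+\D .
\]
It controls $\|u-\vp\|^2$ and the variance of $Y$, and $|\xi[u]-\xi[v]|\le C(\sqrt{\mc E}+|z|)$. Since $\vr_q$ is transported by $u$, we have $\frac d{dt}\frac12\|\vp\|^2=\langle\vp,\partial_t\vp+u\cdot\nabla\vp\rangle$. We add this identity to \eqref{en} and subtract \eqref{mom}. Using $u\otimes u:\nabla\vp=0$ in the bodies and Young's inequality for the viscous term, we obtain
\[
\mc E(\tau)\le\mc E(0)+C\nu+\int_0^\tau\langle f-\partial_t\vp-\vp\cdot\nabla\vp,u-\vp\rangle+C\int_0^\tau(1+k)\mc E .
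\]
Because $u-\vp\in H_q$, estimate \eqref{res} applies. The function $y=\mc E+|z|^2$ thus satisfies
\[
y(\tau)\le C\Delta^2+C\int_0^\tau(1+k)y+C\int_0^\tau\|f-g\|_{L^2}\sqrt y .
\]
Gronwall's lemma gives $y\le C\Delta^2$. If $r$ is small, the continuous curve $q$ cannot leave the chosen neighborhood of $q^*$, and the estimate holds on $[0,S)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:generic}}

Let $n\in\mathbb N$. For each reference solution $\alpha=(q^*,v,g)$ on $[0,n]$, apply Proposition \ref{p:stab} with $K=n$. Choose $r_\alpha\in(0,1/n]$ so small that $\Delta\le2r_\alpha$ implies $\Delta\le r$, $C\Delta^2\le n^{-2}$ and
\begin{equation}\label{half}
h(q(t))\ge\tfrac12\min_{[0,n]}h(q^*).
\end{equation}
Put
\[
\mc O_\alpha=\big\{(u_0,f)\in\mc X:\ \|u_0-v(0)\|+\|f-g\|_{L^1(0,n;L^2(\Omega))}<r_\alpha\big\},\qquad\mc O_n=\bigcup_\alpha\mc O_\alpha .
\]
Each $\mc O_n$ is open and dense. For $n\ge\max(T,K)$, inequality \eqref{half} proves the first assertion of the theorem. By Baire's theorem, $\mc G=\bigcap_n\mc O_n$ is a dense $G_\delta$ set.

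Let $(u_0,f)\in\mc G$. For each $n$ choose a reference solution $\alpha_n=(q_n,v_n,g_n)$ on $[0,n]$ with $(u_0,f)\in\mc O_{\alpha_n}$. The data of $\alpha_j$ converge to $(u_0,f)$. For fixed $n$ and large $j$ they therefore satisfy the inequality defining $\mc O_{\alpha_n}$. Smooth solutions are measure-valued solutions, so $(q_j,v_j)$ is within $1/n$ of $(q_n,v_n)$ on $[0,n]$. Hence $v_j\to u$ in $C([0,T];L^2(\Omega))$ and $q_j\to q$ in $C^1([0,T])$ for every $T$. By \eqref{half}, $q$ takes its values in $Q$.

The energy equality passes to the limit. For the momentum equation, let $\vp$ be a test function along $q$, and write $q_j=e^{z_j}q$ with $z_j\to0$ in $C^1$. We multiply the equations for $v_j$ by $(\Psi_{q,z_j})_*\vp$. The fluid and rigid parts of these fields converge uniformly to those of $\vp$, together with their first derivatives. The strong convergence of $v_j$ then gives \eqref{mom} with $Y=\delta_u$ and $\mu=0$. This proves (i).

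Take any measure-valued solution with the data $(u_0,f)$ and restrict it to $[0,T)$, where $T$ is smaller than its lifespan. For all $n\ge\max(T,\int_0^Tk)$, Proposition \ref{p:stab} compares it with $\alpha_n$, with the bound $n^{-2}$. Letting $n\to\infty$ proves (ii).

Finally, let $n\ge T$ and $\sqrt\nu\le r_{\alpha_n}$. Every Leray--Hopf solution then satisfies \eqref{half} on its interval of existence within $[0,n]$, so it has no collision there. It stays within $1/n$ of $(q_n,v_n)$, and so does $(q,u)$. This proves (iii). \qed

\section{Appendix}\label{s:app}

\subsection{Rearrangement by a smooth flow}

The following fact is standard; compare \cite{BG}.

\begin{Lemma}\label{l:stir}
Let $\theta,\theta'$ be bounded measurable functions with the same distribution on an open rectangle $D\subset\R^2$, and let $\delta>0$. There is a stream function in $C_c^\infty((0,1)\times D)$ whose time-one map $X$ satisfies $\|\theta\circ X^{-1}-\theta'\|_{L^2(D)}<\delta$.
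\end{Lemma}

\begin{proof}
The averages of $\theta$ and $\theta'$ over the cells of a fine grid have nearby distributions. Sorting the values shows that one is close in $L^2$ to a permutation of the other. It is therefore enough to exchange two adjacent cells, up to a set of small measure.

Place the origin at the center of their union. Take a smooth norm $\mathsf N$ whose closed unit ball lies in the interior of this union and nearly fills it. The Hamiltonian $\mathsf N^2$ is even and homogeneous of degree two. All its orbits thus have the same period, and its flow equals $-\mathrm{id}$ after half a period. Replace $\mathsf N^2$ by a smooth function of $\mathsf N$ that is constant near $0$, vanishes for $\mathsf N\ge1$, and equals $\mathsf N^2-1$ on most of $(0,1)$. Its flow performs the exchange. We concatenate finitely many such flows and reparametrize time.
\end{proof}

\subsection{A smooth force with a given projection}

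\begin{Lemma}\label{l:force}
Let $q:[0,T]\to Q$ and $r(t)\in V_{q(t)}$ be smooth, and let $\delta>0$. There is $\tilde g\in C^\infty([0,T]\times\overline\Omega)$ with $\PP\tilde g=r$ and $\sup_t\|\tilde g-r\|_{L^2(\Omega)}\le\delta$.
\end{Lemma}

\begin{proof}
Extend the fluid part of $r$ smoothly into the bodies. Join it to the rigid parts of $r$ by a cutoff in a thin layer inside each body. This changes $r$, and the moments $\int_{\B_i(q)}\vr_q\,r\cdot\eta$ with $\eta\in\mc R$, by an arbitrarily small amount. Restore the moments by adding, in each body, a small rigid field multiplied by a fixed interior bump function carried by the body. The resulting difference $\tilde g-r$ is orthogonal to $H_q$.
\end{proof}

\subsection{Removal of the slip}

\begin{Lemma}\label{l:noslip}
For every motion $(q,u)$ and $\delta>0$ there is a motion $(q,\tilde u)$ such that $\tilde u$ is smooth on $[0,T]\times\Omega$, vanishes near $\partial\Omega$, and satisfies $\sup_t\big(\|\tilde u-u\|+\|\A[\tilde u]-\A[u]\|\big)\le\delta$.
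\end{Lemma}

\begin{proof}
We use Kato's corrector \cite{K}. Write $u=\Lambda+Z_*b$ as in Section \ref{s:sub}, and let $d$ be the distance to $\partial\F_0$. The field $b$ is divergence-free and tangent to $\partial\F_0$. The homotopy formula along the normals therefore gives a smooth potential $A$ in a collar of the boundary, with $\curl A=b$ and $A=O(d)$. Let $\chi\in C_c^\infty([0,1))$ equal one near zero, and put
\[
\tilde u=u-c,\qquad c=Z_*\curl\big(\chi(d/\eta)A\big)\ \text{ in the fluid},\qquad c=0\ \text{ in the bodies}.
\]
Then $\tilde u=\Lambda$ near $\partial\F_q$. The field $c$ is supported in a layer of width $O(\eta)$. In that layer $c$, $(\partial_t+\Lambda\cdot\nabla)c$ and the tangential derivatives of $c$ are $O(1)$. The normal derivative of $c$ is $O(1/\eta)$, and the normal components of $c$ and of $u-\Lambda$ are $O(\eta)$. Hence
\[
(\partial_tu+u\cdot\nabla u)-(\partial_t\tilde u+\tilde u\cdot\nabla\tilde u)=(\partial_t+\Lambda\cdot\nabla)c+(u-\Lambda-c)\cdot\nabla c+c\cdot\nabla u
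\]
is bounded uniformly in $\eta$. Both this field and $c$ are therefore $O(\sqrt\eta)$ in $L^2$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ABC} L. Alp\"oge, T. Buckmaster, M. P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.

\bibitem{BDS} Y. Brenier, C. De Lellis, L. Sz\'ekelyhidi Jr., Weak-strong uniqueness for measure-valued solutions, Comm. Math. Phys. 305 (2011).

\bibitem{BG} Y. Brenier, W. Gangbo, $L^p$ approximation of maps by diffeomorphisms, Calc. Var. Partial Differential Equations 16 (2003).

\bibitem{CKNRT} M. Caggio, O. Kreml, \v S. Ne\v casov\'a, A. Roy, T. Tang, Measure-valued solutions and weak-strong uniqueness for the incompressible inviscid fluid--rigid body interaction, J. Math. Fluid Mech. 23 (2021).

\bibitem{Ch} C. Cheverry, Cascade of phases in turbulent flows, Bull. Soc. Math. France 134 (2006).

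\bibitem{C} D. Coutand, Finite-time singularity formation for incompressible Euler moving interfaces in the plane, Arch. Ration. Mech. Anal. 232 (2019).

\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations, Arch. Ration. Mech. Anal. 195 (2010).

\bibitem{DE} B. Desjardins, M. J. Esteban, On weak solutions for fluid-rigid structure interaction: compressible and incompressible models, Comm. Partial Differential Equations 25 (2000).

\bibitem{DM} R. J. DiPerna, A. J. Majda, Oscillations and concentrations in weak solutions of the incompressible fluid equations, Comm. Math. Phys. 108 (1987).

\bibitem{FM} E. Feireisl, V. M\'acha, On the motion of rigid bodies in a perfect fluid, arXiv:1910.09898.

\bibitem{Ga} L. Galeati, The 2D Euler equations are well-posed for generic initial data in $L^2$, arXiv:2604.14100.

\bibitem{GH} D. G\'erard-Varet, M. Hillairet, Existence of weak solutions up to collision for viscous fluid-solid systems with slip, Comm. Pure Appl. Math. 67 (2014).

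\bibitem{GST} O. Glass, F. Sueur, T. Takahashi, Smoothness of the motion of a rigid body immersed in an incompressible perfect fluid, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem{H} M. Hillairet, Lack of collision between solid bodies in a 2D incompressible viscous flow, Comm. Partial Differential Equations 32 (2007).

\bibitem{HT} M. Hillairet, T. Takahashi, Collisions in three-dimensional fluid structure interaction problems, SIAM J. Math. Anal. 40 (2009).

\bibitem{HM} J.-G. Houot, A. Munnier, On the motion and collisions of rigid bodies in an ideal fluid, Asymptot. Anal. 56 (2008).

\bibitem{HST} J.-G. Houot, J. San Mart\'in, M. Tucsnak, Existence of solutions for the equations modeling the motion of rigid bodies in an ideal fluid, J. Funct. Anal. 259 (2010).

\bibitem{IW} A. Inoue, M. Wakimoto, On existence of solutions of the Navier--Stokes equation in a time dependent domain, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 24 (1977).

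\bibitem{Kac} M. Kac, Foundations of kinetic theory, Proc. Third Berkeley Symposium on Mathematical Statistics and Probability, vol. III, 1956.

\bibitem{K} T. Kato, Remarks on zero viscosity limit for nonstationary Navier--Stokes flows with boundary, Seminar on Nonlinear Partial Differential Equations, Springer, 1984.

\bibitem{LMP} S. Lanthaler, S. Mishra, C. Par\'es-Pulido, Statistical solutions of the incompressible Euler equations, arXiv:1909.06615.

\bibitem{LW} Q. Li, E. Wiedemann, Weak-strong uniqueness for a rigid body immersed in an inviscid compressible fluid, arXiv:2603.03151.

\bibitem{Li} S. Lindberg, On the integrability properties of Leray--Hopf solutions of the Navier--Stokes equations on $\R^3$, arXiv:2412.13066.

\bibitem{L} P.-L. Lions, Mathematical Topics in Fluid Mechanics, Vol. 1: Incompressible Models, Oxford University Press, 1996.

\bibitem{MR} A. Munnier, K. Ramdani, Asymptotic analysis of a Neumann problem in a domain with cusp. Application to the collision problem of rigid bodies in a perfect fluid, SIAM J. Math. Anal. 47 (2015).

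\bibitem{O} F. Oschmann, To collide, or not to collide, that is the question -- a survey, arXiv:2408.00010.

\bibitem{Sh} A. Shnirelman, On the $L^2$-instability and $L^2$-controllability of steady flows of an ideal incompressible fluid, Journ\'ees \'Equations aux D\'eriv\'ees Partielles (1999), Exp. 13.

\bibitem{Su} F. Sueur, A Kato type theorem for the inviscid limit of the Navier--Stokes equations with a moving rigid body, Comm. Math. Phys. 316 (2012).

\bibitem{SW} L. Sz\'ekelyhidi Jr., E. Wiedemann, Young measures generated by ideal incompressible fluid flows, Arch. Ration. Mech. Anal. 206 (2012).

\end{thebibliography}

\end{document}
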